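\documentclass{amsart}
\usepackage{amssymb, enumitem, hyperref}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\Law}{Law}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Maximal averages over Ahlfors regular sets]{Maximal averages over Ahlfors regular sets:\\ the sharp regularity threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much smoothness is needed to bound the maximal operator generated by the dilates of an arbitrary Ahlfors $s$-regular measure on the line, $0<s<1$. For every such measure, the operator maps $W^{\sigma,p}$ to $L^p$ when
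\begin{displaymath}
\sigma>(1-s)\max\Big\{\frac{1+s}{p}-s,\,0\Big\},
\end{displaymath}
and the threshold cannot be lowered in this class. In particular, an arbitrarily small amount of smoothness always suffices precisely when $p\ge 1+1/s$. The upper bound applies to the middle-third Cantor measure. The lower bound shows that the exponent $1/s$, which is sharp for some random measures, is not the right one in general: in every dimension $s<1$, some bi-Lipschitz image of a self-similar measure has a maximal operator that is unbounded on $L^2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The subject of this paper is the maximal operator obtained by averaging a function over the dilates of a Cantor set. The known bounds for such operators concern measures built for the purpose, usually at random. Here the measure is given, and we assume only that it is Ahlfors regular. We find the exact regularity threshold for this class. The upper bound is Theorem \ref{thm:upper}, and it rests on a $\delta$-discretized incidence estimate, Theorem \ref{thm:discrete}. The matching lower bound is Theorem \ref{thm:lower}.

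\subsection{Cantor maximal operators}

Let $\nu$ be a compactly supported probability measure on $\R$. Write
\begin{displaymath}
A_rf(x):=\int f(x+r\theta)\,d\nu(\theta),\qquad
M_\nu f:=\sup_{1\le r\le2}|A_rf|,\qquad
\overline M_\nu f:=\sup_{0<r\le 2}|A_rf|.
\end{displaymath}
These are one-dimensional analogs of the spherical maximal operator of Stein \cite{Stein} and Bourgain \cite{Bourgain86}. Neither curvature nor the Fourier decay required by Rubio de Francia's theorem \cite{RdF} is available for singular measures on the line.

{\L}aba and Pramanik \cite{LP} constructed random Cantor measures of any dimension $s\in(2/3,1)$ for which $M_\nu$ is bounded on $L^p$ when $p>(2-s)/s$. Shmerkin and Suomala \cite{SS} treated an Ahlfors regular random model for all $s>1/2$. They obtained boundedness on $L^2$, and for $s=1-1/(2d)$, $d\ge2$ an integer, they reached the range $p>1/s$. The indicator of a short interval shows that no measure of dimension $s$ can do better than $1/s$, see \cite[Lemma 1.2]{SS}. Both papers raise the question of how the range of $p$ depends on $s$.

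{\L}aba \cite{Laba} considered the estimate with a small loss of derivatives,
\begin{equation}\label{eq:sobolev}
\|M_\nu f\|_{L^p}\lesssim\|f\|_{W^{\sigma,p}}.
\end{equation}
Given $p\ge2$ and $\sigma>0$, she constructed self-similar measures satisfying \eqref{eq:sobolev}, with digits taken from a $\Lambda(p)$ set. For a prescribed measure much less is known. Hochman \cite{Hochman17} studied the related geometric problem of sets that contain a scaled copy of a given Cantor set around many points.

Recall that $\nu$ is \emph{Ahlfors $s$-regular} if $C^{-1}r^s\le\nu(B(x,r))\le Cr^s$ for some $C\ge1$ and all $x\in\spt\nu$, $0<r\le1$. For such a measure, \eqref{eq:sobolev} is elementary when $\sigma>(1-s)/p$, and the short interval example rules it out when $\sigma<1/p-s$. The recent Furstenberg set theorem of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} improves the elementary exponent to $o(1/p)$ as $p\to\infty$, see \S\ref{s:discrete}. It does not give a fixed $p$ for which every $\sigma>0$ is admissible.

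\subsection{The optimal threshold}

For $0<s<1$ and $p\ge1$, put
\begin{displaymath}
\sigma_s(p):=(1-s)\max\Big\{\frac{1+s}{p}-s,\,0\Big\}.
\end{displaymath}
Thus $\sigma_s(p)=0$ if and only if $p\ge1+1/s$.

\begin{theorem}\label{thm:upper}
Let $0<s<1$, and let $\nu$ be a compactly supported Ahlfors $s$-regular probability measure on $\R$. If $1<p<\infty$ and $\sigma>\sigma_s(p)$, then
\begin{displaymath}
\|\overline M_\nu f\|_{L^p}\lesssim_{\nu,p,\sigma}\|f\|_{W^{\sigma,p}},\qquad f\in\mathcal S(\R).
\end{displaymath}
\end{theorem}

For instance, any translate of the middle-third Cantor measure satisfies \eqref{eq:sobolev} for all $\sigma>0$ and $p\ge\log_26$. As usual, a differentiation theorem follows. In the statement, $f$ is defined pointwise by its Littlewood--Paley series.

\begin{corollary}\label{cor:diff}
Let $\nu,p,\sigma$ be as in Theorem \ref{thm:upper}, and let $f\in W^{\sigma,p}(\R)$. Then $A_rf(x)\to f(x)$ as $r\to0$ for Lebesgue almost every $x$.
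\end{corollary}

In view of \cite{SS}, one might expect that $\sigma_s(p)$ can be replaced by the smaller number $\max\{1/p-s,0\}$. It cannot be lowered at all.

\begin{theorem}\label{thm:lower}
Let $0<s<1$, $1<p<1+1/s$ and $0\le\sigma<\sigma_s(p)$. There is an Ahlfors $s$-regular probability measure $\nu$ on $[1,2]$ for which \eqref{eq:sobolev} fails. It is the image of a strongly separated self-similar measure under a bi-Lipschitz map.
\end{theorem}

Since $1+1/s>2$, the $L^2$ theorem of \cite{SS} does not extend to all Ahlfors regular measures, however close $s$ is to $1$.

\begin{remark}
Two things are not claimed. First, we do not reach $\sigma=0$. In particular, we do not decide whether the maximal operator of the middle-third Cantor measure is bounded on some $L^p$ with $p<\infty$. Second, the threshold is sharp for the class of Ahlfors $s$-regular measures, not for each of its members. The measure in Theorem \ref{thm:lower} and its regularity constant depend on $p$ and $\sigma$.
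\end{remark}

\subsection{Discretized formulation}\label{s:discrete}

Write $|E|_\rho$ for the number of dyadic intervals of length $\rho$ that meet $E\subset\R$. Only an upper bound on covering numbers is needed in the next statement.

\begin{theorem}\label{thm:discrete}
Fix $s\in(0,1]$, $C\ge1$ and $\e>0$. The following holds for all sufficiently small dyadic $\delta$ and all $\lambda\in(0,1]$. Let $\cC\subset\delta\Z\cap[-C,C]$ satisfy
\begin{equation}\label{eq:covering}
|\cC\cap I|_\rho\le C(|I|/\rho)^s\quad\text{for all intervals $I$ and dyadic $\rho\in[\delta,|I|]$.}
\end{equation}
Let $P\subset\delta\Z\cap[0,1]$. For each $x\in P$, let $r(x)\in\delta\Z\cap[1,2)$, and let $\cC(x)\subset\cC$ have at least $\lambda\delta^{-s}$ elements. Then
\begin{displaymath}
\Big|\bigcup_{x\in P}\big(x+r(x)\,\cC(x)\big)\Big|_\delta\ge\delta^\e\lambda^{1+1/s}|P|.
\end{displaymath}
\end{theorem}

The closest earlier result is the dense case $\lambda\ge\delta^{\e'}$, with $\e'$ small in terms of $\e$. For Ahlfors regular $\cC$, it is contained in the Katz--Tao form of the main theorem of \cite{CSWZ}, applied to the points $(x,r(x))$. A bound for a fixed $p$ requires all densities $\lambda$, and then the sets $\cC(x)$ may be trivial on long ranges of scales. The content of Theorem \ref{thm:discrete} is the power of $\lambda$, which is optimal by the example in Section \ref{sec:examples}.

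\subsection{Proof strategy and related ideas}

Regard each $x\in P$ as the line $\theta\mapsto x+r(x)\theta$, and choose a random incidence $(X,\Theta)$ with $\Theta\in\cC(X)$. Let $R=r(X)$ and $Y=X+R\Theta$. We bound the entropy of $Y$ from below in three steps.
\begin{enumerate}[label=(\roman*)]
\item If the point $(\Theta,Y)$ determines the slope $R$, the lines are essentially disjoint, and the loss is a factor $\lambda$. Otherwise, we fix one of the first binary digits of $R$ that $(\Theta,Y)$ does not determine, say digit $i$.
\item For most $j$, the lines through a typical $2^{-j}\times2^{-i-j}$ parallelogram form an approximate product configuration. This follows from two applications of the chain rule, one in $i$ and one in $j$.
\item If $\Theta$ branches at scale $2^{-j}$, one can move forward along one slope and back along another. The result is a vertical translation that almost preserves the local measure, so there is no loss at scale $2^{-i-j}$. By \eqref{eq:covering}, there are at most about $s^{-1}\log(1/\lambda)$ scales at which $\Theta$ does not branch. They cost the remaining factor $\lambda^{1/s}$.
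\end{enumerate}

The principle that branching of the directions at almost every scale forces optimal incidence bounds is due to Orponen and Shmerkin \cite{OS} and to \cite{CSWZ}. We do not use their theorems, and the proof below is self-contained. The sum over scales is a version of the local entropy averages of Hochman and Shmerkin \cite{HS}. Finding approximately independent scales by the chain rule is familiar from Hochman's inverse theorem \cite{Hochman14} and from Tao's entropy decrement argument \cite{Tao}. Step (iii) is a discrete relative of the fact that a planar measure with two independent Alberti representations is absolutely continuous, see \cite{DR}. For the passage from almost invariance to large entropy, compare \cite{Hochman14} and \cite[Lemma 13]{BV}.

The example starts from the short interval construction of \cite[Lemma 1.2]{SS}. There, any one of the many small pieces of $\spt\nu$ could be moved into the target interval. We use this choice to gain a second compression, by making each piece a differently dilated copy of one Cantor set with a small product set.

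\subsection{Notation}

We write $\log$ for the logarithm in base $2$ and $\ln$ for the natural logarithm. For $m\in\Z$, let $[x]_m:=2^{-m}\lfloor2^mx\rfloor$. The symbol $|\cdot|$ denotes cardinality or Lebesgue measure. The spaces $W^{\sigma,p}$ are the Bessel potential spaces.

Shannon entropy and mutual information are denoted by $H$ and $I$. We use the chain rule, data processing, and Pinsker's inequality freely, see \cite{CT}. For probability measures, $\|\mu-\mu'\|:=\sup_A|\mu(A)-\mu'(A)|$, and $S_v\mu$ is the translate of $\mu$ by $v$.

\section{Approximate independence and local entropy}\label{sec:prelim}

\subsection{Approximate independence}

For random variables $A,B,\cO$, define
\begin{displaymath}
\dep(A;B\mid\cO):=\E\,\big\|\Law(A,B\mid\cO)-\Law(A\mid\cO)\times\Law(B\mid\cO)\big\|.
\end{displaymath}
We write $\dep(A;B)$ when there is no conditioning.

\begin{lemma}\label{lem:dep}
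We have $\dep(A;B\mid\cO)\le\sqrt{I(A;B\mid\cO)}$. Moreover, if the joint law of $(A,B,\cO)$ is changed by at most $\e$ in total variation, then $\dep(A;B\mid\cO)$ changes by at most $4\e$.
\end{lemma}

\begin{proof}
The first claim follows from Pinsker's and Jensen's inequalities. For the second, let $\PP,\PP'$ be the two joint laws. The quantity $\dep(A;B\mid\cO)$ is the distance between $\PP$ and $\PP_{A\mid\cO}\PP_{B,\cO}$, and
\begin{displaymath}
\|\PP_{A\mid\cO}\PP_{B,\cO}-\PP'_{A\mid\cO}\PP'_{B,\cO}\|
\le\|\PP_{B,\cO}-\PP'_{B,\cO}\|+\|\PP_{A\mid\cO}\PP'_{\cO}-\PP'_{A,\cO}\|\le3\e.\qedhere
\end{displaymath}
\end{proof}

\subsection{Two slopes give a translation}

In the next lemma, $Z$ and $U$ should be thought of as the intercept and slope of a random line, and $(\tau,Z+U\tau)$ as a random point on it.

\begin{lemma}\label{lem:two-slopes}
Let $U,\tau,Z$ be real random variables, with $U$ and $\tau$ finitely valued. Put
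\begin{displaymath}
e:=\dep\big(U;(\tau,Z+U\tau)\big)+\dep\big(\tau;(U,Z)\big),\qquad\mu_u:=\Law(Z\mid U=u).
\end{displaymath}
Let $u,u',t,t'$ be independent, with $u,u'$ distributed as $U$ and $t,t'$ distributed as $\tau$. Then
\begin{displaymath}
\E\,\|S_{(u-u')(t-t')}\mu_u-\mu_u\|\le4e.
\end{displaymath}
\end{lemma}

\begin{proof}
Let $\rho_t:=\Law(Z+U\tau\mid\tau=t)$. Consider two probability measures on triples $(u,t,z)$. In both, $u$ and $t$ are independent copies of $U$ and $\tau$. Given $(u,t)$, the law of $z$ is $\rho_t$ in the first measure and $S_{ut}\mu_u$ in the second. The distances from $\Law(U,\tau,Z+U\tau)$ to these measures are the two terms in $e$. Hence $\E\|S_{ut}\mu_u-\rho_t\|\le e$.

Using this for $u$ and $u'$, we obtain $\E\|S_{(u-u')t}\mu_u-\mu_{u'}\|\le2e$. The same holds with $t'$ in place of $t$, and the triangle inequality completes the proof.
\end{proof}

\subsection{Almost invariant measures have large entropy}

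For $T\in\mathbb N$ and a probability measure $\mu$ on $\R$, let
\begin{displaymath}
h_T(\mu):=H\big([Z]_0\,\big|\,[Z]_{-T}\big)\in[0,T],\qquad Z\sim\mu.
\end{displaymath}
The function $h_T$ is concave. Since revealing the component of a two-term mixture costs at most one bit, we also have $h_T((1-a)\mu+a\mu')\le(1-a)h_T(\mu)+aT+1$ for $a\in[0,1]$. Applying both facts to the common part of two measures gives
\begin{equation}\label{eq:continuity}
h_T(\mu)\ge h_T(\mu')-T\|\mu-\mu'\|-1.
\end{equation}

\begin{lemma}\label{lem:invariant}
If $0<|v|\le1$, then $h_T(\mu)\ge T-4-T2^T|v|^{-1}\|S_v\mu-\mu\|$.
\end{lemma}

\begin{proof}
Let $m:=\lfloor2^T/|v|\rfloor$ and $\mu':=m^{-1}\sum_{k=0}^{m-1}S_{kv}\mu$. Then $\|\mu-\mu'\|\le m\|S_v\mu-\mu\|$. The uniform measure on any translate of $\{0,v,\ldots,(m-1)v\}$ gives mass at most $2^{2-T}$ to each unit interval, and it meets at most two dyadic intervals of length $2^T$. Its value of $h_T$ is therefore at least $T-3$. By concavity $h_T(\mu')\ge T-3$, and the claim follows from \eqref{eq:continuity}.
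\end{proof}

\section{The discretized estimate}\label{sec:discrete}

In this section we prove Theorem \ref{thm:discrete}.

\subsection{Initial setup}

\subsubsection{Fixing parameters}

Write $\delta=2^{-n}$. Fix a large integer $T$, and set
\begin{displaymath}
\eta:=T^{-1}\log T,\qquad K:=4T.
\end{displaymath}
We take $n$ large in terms of $T$. Constants in the $O(\cdot)$ notation depend only on $s$ and $C$ unless a subscript says otherwise. We may assume that $P\ne\varnothing$ and that every $\cC(x)$ has exactly $\lceil\lambda\delta^{-s}\rceil$ elements.

\subsubsection{A uniform family of incidences}

Let $\mathcal T:=\{(x,\theta):x\in P,\ \theta\in\cC(x)\}$. To each $(x,\theta)\in\mathcal T$ we attach
\begin{displaymath}
y:=[x+r(x)\theta]_n=x+[r(x)\theta]_n.
\end{displaymath}
For fixed $(\theta,y)$, the slope $r(x)$ determines $x$. The fiber of $\mathcal T$ over $(\theta,y)$ can thus be identified with a subset of $\delta\Z\cap[1,2)$.

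We say that $F\subset\delta\Z\cap[1,2)$ is \emph{uniform with branching numbers $(N_k)_{0\le k<n/T}$} if every dyadic interval of length $2^{-kT}$ that meets $F$ contains exactly $N_k$ dyadic intervals of length $\max\{2^{-(k+1)T},\delta\}$ that meet $F$. Every nonempty $F$ has a uniform subset of relative size at least $(2T+2)^{-\lceil n/T\rceil}$ whose branching numbers are powers of $2$. This is a standard pigeonholing, see \cite{Bourgain10}. Working from the finest scale upward, one sorts the intervals by the dyadic size of their number of children, keeps the class carrying most points, and discards at most half of the children.

Apply this in each fiber, and then keep the most popular of the at most $(T+1)^{\lceil n/T\rceil}$ sequences $(N_k)$. We obtain $\mathcal T'\subset\mathcal T$ with $|\mathcal T'|\ge2^{-O(\eta n)}|\mathcal T|$, all of whose nonempty fibers are uniform with the same branching numbers.

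Let $(X,\Theta)$ be uniformly distributed on $\mathcal T'$, and put
\begin{displaymath}
R:=r(X),\qquad Y:=[X+R\Theta]_n,\qquad R_i:=[R]_i,\qquad\Theta_j:=[\Theta]_j,
\end{displaymath}
and $D:=sn-H(\Theta\mid X)$. We have $H(X)\le\log|P|$ and $H(\Theta\mid X)\le\log\lceil\lambda\delta^{-s}\rceil$, while the sum of these entropies is $\log|\mathcal T'|$. Hence
\begin{displaymath}
H(X)\ge\log|P|-O(\eta n),\qquad D\le\log(1/\lambda)+O(\eta n).
\end{displaymath}
By \eqref{eq:covering}, $H(\Theta)\le sn+O(1)$. In particular $D\ge-O(1)$, and
\begin{equation}\label{eq:info}
H(\Theta)-H(\Theta\mid X)\le D+O(1).
\end{equation}
The covering number in the theorem is at least $2^{H(Y)}$, and $\eta\to0$ as $T\to\infty$. It is therefore enough to prove that
\begin{equation}\label{eq:goal}
H(Y)\ge H(X)-(1+1/s)D-O(\eta n).
\end{equation}

\subsubsection{The case of essentially disjoint lines}

Call an integer $i=kT$ a \emph{branching level} if $i\le n-K-T$ and $N_k\ge8$. Suppose that there are at most $\eta n/T$ branching levels. Then
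\begin{displaymath}
H(R\mid\Theta,Y)=\sum_k\log N_k=O(\eta n).
\end{displaymath}
Since $(\Theta,Y,R)$ determines $X$, it follows that
\begin{displaymath}
H(X)+H(\Theta\mid X)=H(\Theta,Y,R)\le H(Y)+H(\Theta)+O(\eta n).
\end{displaymath}
Together with \eqref{eq:info}, this gives \eqref{eq:goal}.

From now on we assume that there are more than $\eta n/T$ branching levels, and we let $\mathcal I$ consist of the first $\lfloor\eta n/T\rfloor+1$ of them. Then
\begin{equation}\label{eq:first}
H(R_i\mid\Theta,Y)=O(\eta n),\qquad i\in\mathcal I.
\end{equation}

\subsection{Finding a good level $i$}

For integers $i,j\ge0$ with $i+j+K\le n$, we use the local coordinates
\begin{align*}
U&:=2^i(R_{i+K}-R_i),& Z&:=2^{i+j}(X+R\Theta_j),\\
\tau&:=2^j(\Theta_{j+K}-\Theta_j),& V&:=2^{i+j}\big(Y-R_i(\Theta-\Theta_j)\big).
\end{align*}
Their dependence on $i,j$ is suppressed. The variables $U$ and $\tau$ lie in $[0,1)$, and each takes at most $2^K$ values. Note that $Z$ is a function of $(X,\Theta_j)$, while $V$ is a function of $(\Theta,Y,R_i)$. From the identity
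\begin{displaymath}
X+R\Theta-R_i(\Theta-\Theta_j)=X+R\Theta_j+(R-R_i)(\Theta-\Theta_j)
\end{displaymath}
we get
\begin{equation}\label{eq:local}
|V-Z-U\tau|\le3\cdot2^{-K},\qquad|V-Z|\le2.
\end{equation}

To avoid boundary effects, we observe $Z$ and $V$ with Gaussian noise. Let $G_1,G_2$ be standard Gaussians, independent of each other and of $(X,\Theta)$. Set $G:=G_1+\sqrt{4^K-1}\,G_2$, which has standard deviation $2^K$. Define
\begin{align*}
a(i,j)&:=I\big(U;(\tau,V+G_1)\,\big|\,R_i,\Theta_j,V+G\big),\\
b(i,j)&:=I\big(\tau;(U,Z+G_1)\,\big|\,R_i,\Theta_j,Z+G\big).
\end{align*}

\begin{lemma}\label{lem:chain}
We have $\sum_ja(i,j)\le K^2$ for each $i$, and $\sum_ib(i,j)\le K^2$ for each $j$.
\end{lemma}

\begin{proof}
Fix $i$, so that $U$ is fixed. For $j\ge0$ let
\begin{displaymath}
\Phi(j):=I\big(U;(\Theta_j,\ Y-R_i\Theta+2^{K-i-j}G_1)\,\big|\,R_i\big)\in[0,K].
\end{displaymath}
Given $(R_i,\Theta_j)$, the variable $V$ is an invertible affine function of $Y-R_i\Theta$. Therefore
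\begin{displaymath}
\Phi(j)=I\big(U;(\Theta_j,V+G)\,\big|\,R_i\big),\qquad
\Phi(j+K)=I\big(U;(\Theta_j,\tau,V+G_1)\,\big|\,R_i\big).
\end{displaymath}
The second expression is unchanged if $V+G$ is added to the observed variables, because $V+G$ is $V+G_1$ plus independent noise. By the chain rule, $a(i,j)=\Phi(j+K)-\Phi(j)$. The sum over each residue class modulo $K$ telescopes to at most $K$, which proves the first claim.

Now fix $j$, so that $\tau$ is fixed, and let
\begin{displaymath}
\Psi(i):=I\big(\tau;(R_i,\ X+R\Theta_j+2^{K-i-j}G_1)\,\big|\,\Theta_j\big)\in[0,K].
\end{displaymath}
The same argument shows that $b(i,j)=\Psi(i+K)-\Psi(i)$, and the second claim follows.
\end{proof}

By Lemma \ref{lem:chain}, some $i\in\mathcal I$ satisfies $\sum_jb(i,j)\le K^2(n+1)/|\mathcal I|=O_T(1)$. We fix this $i$ for the rest of the proof, and write
\begin{displaymath}
J:=n-i-K\ge T,\qquad\e_j:=\sqrt{a(i,j)}+\sqrt{b(i,j)}+2^{-K}\quad(0\le j\le J).
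\end{displaymath}
By Cauchy--Schwarz, for $n$ large,
\begin{equation}\label{eq:errors}
\sum_{j=0}^J\e_j\le O_T(\sqrt n)+2^{-K}n\le2^{1-K}n.
\end{equation}

\subsection{Counting the scales without branching}

For $0\le j\le J$, let
\begin{displaymath}
\cO:=(R_i,\Theta_j,V+G).
\end{displaymath}
We call a value of $\cO$ \emph{good} if two independent samples $t,t'$ from $\Law(\tau\mid\cO)$ satisfy $|t-t'|\ge2^{-T}$ with probability at least $1/T$. Let $\beta_j$ be the probability that $\cO$ is not good.

\begin{lemma}\label{lem:bad}
We have $\sum_{j=0}^J\beta_j\le D/s+O(n/T)$.
\end{lemma}

\begin{proof}
For $0\le j\le n-T$, put
\begin{displaymath}
d_j:=sT+\log C-H(\Theta_{j+T}\mid\Theta_j,X).
\end{displaymath}
By \eqref{eq:covering}, $\Theta_{j+T}$ takes at most $C2^{sT}$ values given $\Theta_j$, so $d_j\ge0$. Along a residue class modulo $T$ there are at most $n/T$ terms, and the conditional entropies add up to at least $H(\Theta\mid X)-O(T)$. Summing over the residue classes, we obtain
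\begin{equation}\label{eq:deficit}
\sum_jd_j\le TD+O(n).
\end{equation}

Now let $j\le J$. If $\cO$ is not good, then some interval of length $2^{1-T}$ has conditional probability more than $1-1/T$ for $\tau$. The conditional entropy of $[\tau]_T$, or equivalently of $\Theta_{j+T}$, is then at most $1+\log3+1\le4$. Hence
\begin{displaymath}
H(\Theta_{j+T}\mid\cO)\le(1-\beta_j)(sT+\log C)+4.
\end{displaymath}
Given $(\Theta_j,X)$, both $R_i$ and $Z$ are known, and $|V-Z|\le2$ by \eqref{eq:local}. The capacity bound for the Gaussian channel gives
\begin{displaymath}
I(\Theta_{j+T};\cO\mid\Theta_j,X)\le I(V;V+G\mid\Theta_j,X)\le\tfrac12\log(1+4^{1-K})\le1.
\end{displaymath}
It follows that $H(\Theta_{j+T}\mid\Theta_j,X)\le H(\Theta_{j+T}\mid\cO)+1$, and so $d_j\ge sT\beta_j-5$. The lemma now follows from \eqref{eq:deficit}.
\end{proof}

\subsection{Large entropy at the other scales}

For $0\le j\le J$, let $W_j:=X+R\Theta_j$, so that $Z=2^{i+j}W_j$. Define
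\begin{displaymath}
g_j:=H\big([W_j]_{i+j}\,\big|\,[W_j]_{i+j-T},R_{i+K},\Theta_j\big)\in[0,T].
\end{displaymath}

\begin{lemma}\label{lem:full}
We have $T-g_j\le T\beta_j+O(1)+O(T^22^{3T}\e_j)$.
\end{lemma}

\begin{proof}
Write $Z':=Z+G_1$. We first claim that
\begin{equation}\label{eq:product}
\dep\big(U;(\tau,Z'+U\tau)\,\big|\,\cO\big)+\dep\big(\tau;(U,Z')\,\big|\,\cO\big)=O(\e_j).
\end{equation}
The first term is obtained from the variables in $a(i,j)$ by replacing $V+G_1$ with $Z'+U\tau$. The second is obtained from the variables in $b(i,j)$ by replacing $Z+G$ with $V+G$. Conditionally on $(X,\Theta)$, each replacement amounts to translating the standard Gaussian vector $(G_1,G_2)$ by $O(2^{-K})$, in view of \eqref{eq:local}. It therefore changes the joint law by $O(2^{-K})$ in total variation, and \eqref{eq:product} follows from Lemma \ref{lem:dep}.

Next we check that the slope is not concentrated. Since $i$ is a branching level, the law of $[U]_T$ given $(\Theta,Y,R_i,G)$ is uniform on at least $8$ values. An interval of length $2^{1-T}$ meets at most three dyadic intervals of length $2^{-T}$. As $\cO$ is a function of $(\Theta,Y,R_i,G)$, we deduce that
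\begin{equation}\label{eq:broad}
\PP\big(|U-u|\ge2^{-T}\,\big|\,\cO\big)\ge\tfrac12,\qquad u\in\R.
\end{equation}

Let $\mu_{\cO,U}:=\Law(Z'\mid\cO,U)$, and set
\begin{displaymath}
\omega:=\min\big\{\|S_v\mu_{\cO,U}-\mu_{\cO,U}\|:v\in4^{-K}\Z,\ 4^{-T}\le|v|\le1\big\}.
\end{displaymath}
Apply Lemma \ref{lem:two-slopes} to $(U,\tau,Z')$ conditionally on $\cO$. Suppose that $\cO$ is good. By \eqref{eq:broad}, for each value of $u$ in that lemma, the translation $v=(u-u')(t-t')$ is admissible in the definition of $\omega$ with probability at least $1/(2T)$. Averaging over $\cO$ and using \eqref{eq:product}, we get
\begin{displaymath}
\E\big[\omega\,\mathbf 1_{\{\cO\text{ good}\}}\big]=O(T\e_j).
\end{displaymath}
Lemma \ref{lem:invariant} gives $h_T(\mu_{\cO,U})\ge T-4-T2^{3T}\omega$. Thus
\begin{displaymath}
H\big([Z']_0\,\big|\,[Z']_{-T},\cO,U\big)=\E\,h_T(\mu_{\cO,U})\ge T(1-\beta_j)-4-O(T^22^{3T}\e_j).
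\end{displaymath}

Dropping $V+G$ from the conditioning does not decrease the left-hand side, and what remains of $(\cO,U)$ is equivalent to $(R_{i+K},\Theta_j)$. Finally, for $m\in\{0,-T\}$, the integer $2^m([Z']_m-[Z]_m)$ is at most $1+|G_1|$ in absolute value, so it has entropy $O(1)$. We may therefore replace $Z'$ by $Z$ at a cost of $O(1)$, which turns the left-hand side into $g_j$.
\end{proof}

Recall that $K=4T$. Lemmas \ref{lem:bad} and \ref{lem:full}, together with \eqref{eq:errors}, yield
\begin{displaymath}
\sum_{j=0}^J(T-g_j)\le TD/s+O(n).
\end{displaymath}
Hence there is a residue class modulo $T$, with elements $j_0<j_1<\cdots<j_\ell$ in $[0,J]$, for which $\sum_{l=1}^\ell(T-g_{j_l})\le D/s+O(n/T)$. Since $\ell T\ge n-i-O(T)$, we conclude that
\begin{equation}\label{eq:gain}
\sum_{l=1}^\ell g_{j_l}\ge n-i-D/s-O(n/T).
\end{equation}

\subsection{Proof of Theorem \ref{thm:discrete}}

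Let
\begin{displaymath}
\mathcal A_j:=\big(R_{i+K},\Theta_j,[W_j]_{i+j}\big).
\end{displaymath}
This is a function of $(X,\Theta_j)$.

Fix $j=j_l$ with $l\ge1$. The difference $W_j-W_{j-T}=R(\Theta_j-\Theta_{j-T})$ is determined by $(R_{i+K},\Theta_j)$ up to an error of $2^{-(i+j-T)}$. Given $(R_{i+K},\Theta_j)$, the variables $[W_j]_{i+j-T}$ and $[W_{j-T}]_{i+j-T}$ thus determine each other up to $O(1)$ possibilities. By the chain rule,
\begin{align*}
H(\mathcal A_j)&=H\big(R_{i+K},\Theta_j,[W_j]_{i+j-T}\big)+g_j\\
&\ge H(\mathcal A_{j-T},\Theta_j)+g_j-O(1)\\
&\ge H(\mathcal A_{j-T})+H(\Theta_j\mid\Theta_{j-T},X)+g_j-O(1).
\end{align*}
Similarly, $H(\mathcal A_{j_\ell},\Theta)\ge H(\mathcal A_{j_\ell})+H(\Theta\mid\Theta_{j_\ell},X)$. We add these inequalities and use \eqref{eq:gain} and $H(\Theta_{j_0})=O(T)$. The result is
\begin{equation}\label{eq:telescope}
H(\mathcal A_{j_\ell},\Theta)\ge H(\mathcal A_{j_0})+H(\Theta\mid X)+n-i-D/s-O(n/T).
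\end{equation}

It remains to estimate the two end terms. Since $X=W_{j_0}-R\Theta_{j_0}$, the variable $\mathcal A_{j_0}$ determines $[X]_i$ up to $O(1)$ possibilities. Hence
\begin{displaymath}
H(\mathcal A_{j_0})\ge H([X]_i)-O(1)\ge H(X)-(n-i)-O(1).
\end{displaymath}
Also, $W_j=X+R\Theta-R(\Theta-\Theta_j)$, so $(Y,\Theta,R_{i+K})$ determines $\mathcal A_{j_\ell}$ up to $O(1)$ possibilities. By \eqref{eq:first},
\begin{displaymath}
H(\mathcal A_{j_\ell},\Theta)\le H(Y,\Theta,R_{i+K})+O(1)\le H(Y)+H(\Theta)+O(\eta n).
\end{displaymath}
Substituting both bounds into \eqref{eq:telescope}, we find that
\begin{displaymath}
H(Y)\ge H(X)-\big(H(\Theta)-H(\Theta\mid X)\big)-D/s-O(\eta n).
\end{displaymath}
By \eqref{eq:info}, this implies \eqref{eq:goal}. The proof of Theorem \ref{thm:discrete} is complete. \qed

\section{From incidences to maximal estimates}\label{sec:maximal}

In this section $\nu$ is as in Theorem \ref{thm:upper}, and implicit constants may depend on $\nu$ and on the exponents. Scales $\delta$ are dyadic. A \emph{$\delta$-step function} is a function that is constant on each dyadic interval of length $\delta$.

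\subsection{A single scale}

\begin{proposition}\label{prop:step}
Let $1<p<\infty$, $\sigma>\sigma_s(p)$ and $\delta\le1$. Then $\|M_\nu f\|_{L^p}\lesssim\delta^{-\sigma}\|f\|_{L^p}$ for every $\delta$-step function $f$.
\end{proposition}

\begin{proof}
Since $\nu(I)\lesssim|I|^s$ for all intervals $I$, we have the pointwise bound
\begin{equation}\label{eq:trivial}
M_\nu f(x)\lesssim\delta^{s-1}\int_{|y-x|\le C_\nu}|f(y)|\,dy,
\end{equation}
where $C_\nu$ depends only on $\spt\nu$. In particular, we may assume that $\delta=2^{-n}$ is small.

Let $E$ be a finite union of dyadic $\delta$-intervals, let $0<\lambda\le1$, and put $\Omega:=\{M_\nu\mathbf 1_E>\lambda\}$. We claim that, for every $\e>0$,
\begin{equation}\label{eq:weak}
|\Omega|\lesssim\delta^{s-1}\lambda^{-1}|E|\qquad\text{and}\qquad|\Omega|\lesssim_\e\delta^{-\e}\lambda^{-1-1/s}|E|.
\end{equation}
The first inequality follows from \eqref{eq:trivial}.

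For the second, let $P:=\{[x']_n:x'\in\Omega\cap[0,1)\}$ and $\cC:=\{[\theta]_n:\theta\in\spt\nu\}$. Ahlfors regularity implies \eqref{eq:covering}. For each $x\in P$, choose $x'$ and $r'\in[1,2]$ with $[x']_n=x$ and $A_{r'}\mathbf 1_E(x')>\lambda$. Choose $r(x)\in\delta\Z\cap[1,2)$ within distance $\delta$ of $r'$, and let
\begin{displaymath}
\cC(x):=\{[\theta]_n:\theta\in\spt\nu,\ x'+r'\theta\in E\}.
\end{displaymath}
Then $|\cC(x)|\gtrsim\lambda\delta^{-s}$, and $x+r(x)\cC(x)$ lies within distance $O(\delta)$ of $E\cap[-C_\nu,C_\nu]$, after enlarging $C_\nu$ if necessary. Theorem \ref{thm:discrete} gives
\begin{displaymath}
|\Omega\cap[0,1)|\le\delta|P|\lesssim\delta^{-\e}\lambda^{-1-1/s}\,|E\cap[-C_\nu-1,C_\nu+1]|.
\end{displaymath}
Summing over integer translates proves \eqref{eq:weak}.

For $1\le q\le1+1/s$, take the geometric mean of the two bounds in \eqref{eq:weak}, with weight $1+s-sq$ on the first. For larger $q$, use the second bound and $\lambda\le1$. In both cases,
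\begin{displaymath}
|\Omega|\lesssim_\e\delta^{-q\sigma_s(q)-\e}\lambda^{-q}|E|.
\end{displaymath}
This is a restricted weak type $(q,q)$ estimate for $M_\nu$, viewed as a sublinear operator on the sequence of values of $f$. Since $\sigma_s$ is continuous, the proposition follows by Marcinkiewicz interpolation between exponents $q$ slightly below and slightly above $p$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper} and Corollary \ref{cor:diff}}

Fix $\sigma'\in(\sigma_s(p),\sigma)$, and let $\chi_\delta:=(2\delta)^{-1}\mathbf 1_{[-\delta,\delta]}$. We first show that, for $g\ge0$ and every dyadic $\delta$,
\begin{equation}\label{eq:all-scales}
\|\overline M_\nu(g*\chi_\delta)\|_{L^p}\lesssim(1+\delta^{-\sigma'})\|g\|_{L^p}.
\end{equation}
The function $g*\chi_\delta$ is dominated by a $\delta$-step function with $L^p$ norm $O(\|g\|_{L^p})$. If $l\ge0$ and $2^l\delta\le1$, then Proposition \ref{prop:step} and rescaling show that the radii $r\in[2^{-l},2^{1-l}]$ contribute $O((2^l\delta)^{-\sigma'}\|g\|_{L^p})$. These bounds form a geometric series, as $\sigma'>0$. For $r\le2\delta$, we have $A_r(g*\chi_\delta)\lesssim g*\chi_{O(\delta)}$. This proves \eqref{eq:all-scales}.

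Let $f=\sum_{n\ge0}f_n$ be a Littlewood--Paley decomposition of $f\in W^{\sigma,p}$, so that $\|f_n\|_{L^p}\lesssim2^{-n\sigma}\|f\|_{W^{\sigma,p}}$. Since $f_n$ is reproduced by a Schwartz kernel at scale $2^{-n}$,
\begin{displaymath}
|f_n|\lesssim\sum_{k\ge0}2^{-k}\,|f_n|*\chi_{2^{k-n}}.
\end{displaymath}
From \eqref{eq:all-scales} we obtain
\begin{equation}\label{eq:sum}
\sum_{n\ge0}\big\|\overline M_\nu|f_n|\big\|_{L^p}\lesssim\sum_{n\ge0}2^{n(\sigma'-\sigma)}\|f\|_{W^{\sigma,p}}\lesssim\|f\|_{W^{\sigma,p}}.
\end{equation}
This proves Theorem \ref{thm:upper}.

By \eqref{eq:sum}, $\sum_n\overline M_\nu|f_n|(x)<\infty$ for almost every $x$. For such $x$ and all $r\le2$, the series $\sum_nf_n(x+r\,\cdot)$ converges absolutely in $L^1(\nu)$, and $A_rf(x)=\sum_nA_rf_n(x)$. Each $f_n$ is continuous, so Corollary \ref{cor:diff} follows from dominated convergence. \qed

\section{Sharpness}\label{sec:examples}

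We now prove Theorem \ref{thm:lower}. Fix $s,p,\sigma$ as in its statement.

\subsection{A Cantor set with a small sumset}

Let $m$ be a large integer, and put $\gamma:=m^{-1/s}$ and $\kappa:=1/\log(1/\gamma)$. Since $s<1$, we can choose $m$ so that
\begin{equation}\label{eq:m}
2m\gamma\le1,\qquad\gamma\le1/300,\qquad\sigma+\kappa<\sigma_s(p).
\end{equation}
Let $F\subset[0,1]$ be the attractor of the maps $z\mapsto\gamma(z+2a)$, $0\le a<m$. Let $\mu$ be the self-similar measure on $F$ with equal weights, which is Ahlfors $s$-regular.

Write $F_\ell$ for the union of the $m^\ell$ intervals of generation $\ell$. These have length $\gamma^\ell$, and their mutual distances are at least $\gamma^\ell$. Thus $|F_\ell|=\gamma^{(1-s)\ell}$. Because the digits form an arithmetic progression,
\begin{equation}\label{eq:sumset}
F_\ell+F_\ell\text{ is a union of at most $(2m)^\ell$ intervals of length $2\gamma^\ell$.}
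\end{equation}

\subsection{The measure $\nu$}

For $k\ge1$, the set $J_k:=[2\gamma^k,3\gamma^k]$ is an interval of generation $k$, and the $J_k$ are pairwise disjoint. Let $N_k>k$ be integers to be chosen later. Let $\mathcal J_k$ be the family of the $m^{N_k-k}$ intervals of generation $N_k$ inside $J_k$. To each $I=[a_I,a_I+\rho]\in\mathcal J_k$, where $\rho=\gamma^{N_k}$, we will assign a number $\psi_I\in[e^{-5},1/2]$.

Define $\varphi\colon F\to[1,2]$ on $F\cap I$ by
\begin{displaymath}
\varphi(a_I+\rho z):=\theta_I+\rho\,\psi_Ie^z\quad(z\in F),\qquad\theta_I:=1+a_I-\rho\,\psi_I.
\end{displaymath}
At all other points of $F$, let $\varphi(z):=1+z$.

On each such $I$, the map $\varphi$ distorts distances by a factor between $e^{-5}$ and $e/2$, and it takes values in $1+I$. Each $I$ is at distance at least $|I|$ from the rest of $F$. It follows that $\varphi$ is bi-Lipschitz, with an absolute constant. Therefore the push-forward $\nu:=\varphi\mu$ is Ahlfors $s$-regular, whatever the choice of the $N_k$ and $\psi_I$.

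\subsection{Choosing the dilations}

Fix $k$, and write
\begin{displaymath}
N:=N_k,\qquad\rho:=\gamma^N,\qquad\ell:=\Big\lfloor\frac{s(N-k)}{1-s}\Big\rfloor,\qquad\delta:=\gamma^{N+\ell}.
\end{displaymath}
By \eqref{eq:m}, $\theta_I\in[0.99,1.01]$. As $\psi_I$ ranges over $[e^{-5},1/2]$, the number
\begin{displaymath}
v_I:=\ln(\psi_I/\theta_I)
\end{displaymath}
takes every value in $[-4,-1]$. We may thus choose the $v_I$, $I\in\mathcal J_k$, independently and uniformly in $[-4,-1]$.

We say that $x\in[-7/4,-5/4]$ is \emph{captured} by $I$ if
\begin{equation}\label{eq:captured}
\ln(-x)+v_I\in F_\ell-3.
\end{equation}
For each such $x$, the set $F_\ell-3-\ln(-x)$ is contained in $[-4,-1]$. So \eqref{eq:captured} has probability $|F_\ell|/3\ge m^{-(N-k)}/3$. By independence, $x$ is captured by some $I\in\mathcal J_k$ with probability at least $1-e^{-1/3}>1/4$. By Fubini's theorem, we can fix the numbers $v_I$ so that the set $\Omega_k$ of captured points has measure at least $1/8$.

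\subsection{Proof of Theorem \ref{thm:lower}}

Let
\begin{displaymath}
E:=\rho\exp(F_\ell+F_\ell-3).
\end{displaymath}
Suppose that $x$ is captured by $I$, and take $r:=-x/\theta_I\in[1,2]$. For every $z\in F$, \eqref{eq:captured} gives
\begin{displaymath}
x+r\varphi(a_I+\rho z)=r\rho\,\psi_Ie^z=\rho\exp\big(\ln(-x)+v_I+z\big)\in E.
\end{displaymath}
Hence
\begin{equation}\label{eq:large}
M_\nu\mathbf 1_E(x)\ge\mu(I)=\rho^s,\qquad x\in\Omega_k.
\end{equation}
This bound does not depend on the choices made for other values of $k$.

In the rest of the proof, implicit constants may depend on $k,m,s,p,\sigma$, but not on $N$. The definition of $\ell$ gives $\gamma^{(1-s)\ell}\sim\rho^s$ and $\rho\sim\delta^{1-s}$. Also, $2^\ell\le2^{N+\ell}=\delta^{-\kappa}$. By \eqref{eq:sumset}, the $2\delta$-neighborhood of $E$ has measure
\begin{displaymath}
\lesssim(2m)^\ell\delta=2^\ell\rho\,\gamma^{(1-s)\ell}\lesssim\delta^{1-s^2-\kappa}.
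\end{displaymath}
Mollifying the indicator of the $\delta$-neighborhood of $E$ at scale $\delta$, we obtain a function $f_k\in C_c^\infty(\R)$ with $f_k\ge\mathbf 1_E$ and
\begin{displaymath}
\|f_k\|_{W^{\sigma,p}}\lesssim\delta^{-\sigma+(1-s^2-\kappa)/p}.
\end{displaymath}
On the other hand, \eqref{eq:large} shows that $\|M_\nu f_k\|_{L^p}\gtrsim\rho^s\sim\delta^{s(1-s)}$. Since $\sigma_s(p)=(1-s^2)/p-s(1-s)$ for $p<1+1/s$, we conclude that
\begin{displaymath}
\frac{\|M_\nu f_k\|_{L^p}}{\|f_k\|_{W^{\sigma,p}}}\gtrsim\delta^{\sigma+\kappa-\sigma_s(p)}.
\end{displaymath}
The exponent is negative by \eqref{eq:m}, and $\delta\to0$ as $N\to\infty$. We can therefore choose each $N_k$ so large that this ratio exceeds $k$. For the resulting measure $\nu$, the estimate \eqref{eq:sobolev} fails. \qed

\end{document}
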